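\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hb}{\overline{\mathbb H}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\one}{{\bf 1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\numberwithin{equation}{section}

\begin{document}

\title{Localized and extended states on the Bethe lattice\\ for Bernoulli and other singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
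We determine the spectral type of the Anderson model on the Bethe lattice at all energies, for every bounded non-constant single site distribution, including the Bernoulli one. The spectrum is purely absolutely continuous where a certain transfer operator has spectral radius larger than $1/K$, with $K$ the branching number, and it is pure point everywhere else. Where the radius is smaller than $1/K$ there is exponential dynamical localization. As applications, we prove localization near the spectral edge for the Anderson--Bernoulli model under an explicit condition, and absolute continuity of the whole spectrum at small disorder. The proof rests on a uniform regularity estimate for the law of the Green function, obtained by a scheme taken from the kinetic theory of granular gases.
\end{abstract}

\centerline{Mathematics Subject Classification Numbers: 82B44, 47B80, 60B20}

\section{Introduction}

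We study the spectrum of the Anderson model on the Bethe lattice when nothing is assumed about the regularity of the random potential. Let $\mathbb B$ be the infinite tree in which each vertex has $K+1\ge3$ neighbors, and let $|x|$ be the distance from $x$ to a fixed vertex $0$. The operator is
\begin{equation}
(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V_x\psi(x)\ ,\qquad \psi\in\ell^2(\mathbb B)\ ,
\end{equation}
where the $V_x$ are independent with common law $\rho$. {\em Throughout, $\rho$ has compact support and is not a point mass.} We write $v_-$ and $v_+$ for the endpoints of its support. The example to keep in mind is the Bernoulli law $\rho=p\delta_0+(1-p)\delta_\lambda$ with $\lambda>0$ and $0<p<1$. The spectrum of $H$ is almost surely $[-2\sqrt K,2\sqrt K]+{\rm supp}\,\rho$, and the question is which part of it is pure point and which part is continuous.

Let $\HH$ be the open upper half plane, and for $z=E+i\eta\in\HH$ let $G(z)=\langle\delta_0,(H-z)^{-1}\delta_0\rangle$. Let $\Gamma(z)$ be the same quantity at the root for the operator $H^+$ on the rooted tree in which each vertex has $K$ children. By the resolvent identity,
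\begin{equation}\label{rec}
\Gamma=-\frac1Z\ ,\qquad Z=\Gamma_1+W\ ,\qquad W=z-V+\Gamma_2+\dots+\Gamma_K\ ,
\end{equation}
and $G=-1/(Z+\Gamma_{K+1})$. Here $V,\Gamma_1,\Gamma_2,\dots$ are independent, and each $\Gamma_i$ has the law of $\Gamma$. From \eqref{rec}, Abou-Chacra, Thouless and Anderson \cite{ATA} predicted in 1973 that the spectral type at $E$ is decided by comparing with $1/K$ the top eigenvalue of an integral operator.

For regular $\rho$ much of this picture is now proved; an early treatment is \cite{KS83}. Localization at large disorder and at extreme energies is due to Aizenman and Molchanov \cite{AM,A}. Aizenman and Warzel \cite{AW} proved complementary criteria for localization and for absolutely continuous spectrum. Building on this and on \cite{Ba}, Aggarwal and Lopatto \cite{AL} obtained sharp mobility edges for large $K$ and unbounded potentials with a Lipschitz density. Drogin and Smart \cite{DrS} showed that for small bounded potentials with a regular density the whole spectrum is delocalized. All these works average over the potential at single sites, and none of them allows $\rho$ to have an atom.

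Much less is known for singular $\rho$. Klein's theorem \cite{Kl} gives purely absolutely continuous spectrum at small disorder on compact subsets of $(-2\sqrt K,2\sqrt K)$; see also \cite{ASW,FHS,JL}. Localization for Bernoulli potentials was proved on $\mathbb Z$ in \cite{CKM}, and near the spectral edge on $\R^d$ and $\mathbb Z^d$ in \cite{BK,DS,LZ,LLZ}. Those proofs use multiscale analysis, which needs slow volume growth. To our knowledge, localization on the Bethe lattice has remained open for every law with an atom, at every energy and every strength of the disorder.

Our approach comes from the work of Carlen, Carrillo and Carvalho \cite{CCC} on inelastic Maxwell molecules. In their equation, as in \eqref{rec}, the nonlinearity is a product of Fourier transforms. They first obtain a very small amount of Fourier decay, uniformly in time, by treating two ranges of frequencies differently: low frequencies are controlled by weak convergence to a smooth limit, and high frequencies by a bound propagated by the equation. The product structure then turns this small amount of regularity into regularity of every order, as in \cite{CGT}, and weak convergence becomes strong convergence. We carry out the same three steps, with the limit $\eta\to0$ in place of $t\to\infty$. Thus the regularity that $\rho$ lacks is supplied by the branching of the tree. Put
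\begin{equation}
\varphi_z(\xi)=\EE\,\ee^{i\xi\Gamma(z)}\ ,\qquad \xi\ge0\ .
\end{equation}
The first step is the following estimate.

\begin{thm}\label{tiny}
For all $\delta>0$ and $B>0$ there is a $\xi_0$ such that $|\varphi_z(\xi)|\le\delta$ whenever $\xi\ge\xi_0$, $z\in\HH$ and $|z|\le B$.
\end{thm}

For a random $a\in\Hb$, the {\em Cauchy projection} is the real variable $a^\flat=\re a+\zeta\im a$, with $\zeta$ an independent standard Cauchy variable. Then $\varphi_z$ is the Fourier transform of the law $\mu_z$ of $\Gamma(z)^\flat$. We shall deduce from Theorem \ref{tiny} that, as $z$ tends to any real $E$, $\mu_z$ converges strongly to a law $\mu_E$ with a smooth density. Let $w_E$ be the density of $E-V+X_2+\dots+X_K$, where the summands are independent and the $X_i$ have law $\mu_E$. On $L^2(\R)$ define
\begin{equation}\label{Tdef}
(T_Ef)(x)=\frac1{|x|}\int_\R w_E\Big(-\frac1x-y\Big)f(y)\,\dd y\ ,\qquad \kappa(E)=\lim_{n\to\infty}\|T_E^n\|^{1/n}\ .
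\end{equation}
This is the operator of \cite{ATA}. Our main result is that their criterion is exact for every $\rho$.

\begin{thm}\label{main}
The function $\kappa$ is continuous on $\R$. Almost surely, the spectrum of $H$ is purely absolutely continuous on the set $\{K\kappa>1\}$ and pure point on the set $\{K\kappa\le1\}$. Moreover, for each compact $I\subset\{K\kappa<1\}$ there are $C<\infty$ and $\theta<1/K$ such that
\begin{equation}\label{dynloc}
\EE\sup_{|f|\le1}\big|\langle\delta_x,f(H)\one_I(H)\delta_0\rangle\big|\le C\theta^{|x|}
\end{equation}
for all $x\in\mathbb B$, the supremum being over Borel functions.
\end{thm}

The criterion can be checked in several regimes.

\begin{thm}\label{regimes}
{\rm(a)} There is a $\lambda_0>0$, depending only on $K$, such that if $v_+-v_-\le\lambda_0$, then almost surely the whole spectrum of $H$ is purely absolutely continuous.

\noindent{\rm(b)} If $\sup_a\rho([a-1,a+1])<1/(4K^4)$, then \eqref{dynloc} holds with $I$ the whole spectrum.

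\noindent{\rm(c)} At the bottom $E_-=v_--2\sqrt K$ of the spectrum,
\begin{equation}\label{edge}
\EE\,\frac1{V-v_-+2\sqrt K}\ \le\ \kappa(E_-)\ \le\ \EE\,\frac1{V-v_-+\sqrt K}\ .
\end{equation}
\end{thm}

In particular, the Anderson--Bernoulli model is localized on an interval at the bottom of its spectrum whenever
$$
p\sqrt K+\frac{(1-p)K}{\lambda+\sqrt K}<1\ .
$$
For $K=2$ and $p=1/2$ this means $\lambda>2$. Some restriction on $p$ is necessary: if $p\ge2/\sqrt K$, the spectrum near the bottom is purely absolutely continuous for every $\lambda$. The top of the spectrum is treated by replacing $V$ with $-V$. Hence for $K\ge16$ no Bernoulli potential, however strong, localizes the whole spectrum.

We do not treat unbounded potentials, and we do not prove that the critical set $\{K\kappa=1\}$ is finite, as \cite{AL} do in their setting. Theorem \ref{main} gives the spectral type on this set whatever its size.

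Section 2 shows that all weak limits of $\mu_z$ are absolutely continuous. Section 3 contains the proof of Theorem \ref{tiny} and of the strong convergence. Theorem \ref{main} is proved in Section 4, and Theorem \ref{regimes} in Section 5. The appendix collects the formulas for the Cauchy projection and for the inversion $a\mapsto-1/a$ in Fourier variables.

\section{Bounds on the limit laws}

Let $\HH^*=\Hb\cup\{\infty\}$, which is compact. A {\em limit law} at $z\in\Hb$ is a weak limit on $\HH^*$ of the laws of $\Gamma(z_j)$, for some $z_j\in\HH$ with $z_j\to z$. In \cite{CCC} the regularity of the limit was known beforehand. Here it has to be proved, and this section is devoted to the following statement.

\begin{thm}\label{limit}
Every limit law is carried by $\Hb$, has no atoms, and satisfies \eqref{rec} in law. Either $\im\Gamma>0$ almost surely, or $\Gamma$ is almost surely real. The law of $\Gamma^\flat$ is absolutely continuous.
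\end{thm}

For $z$ in a compact subset of $\HH$, $\Gamma(z)$ stays in a deterministic compact subset of $\HH$, because $|\Gamma|\le1/\eta$ and $\im\Gamma\ge\eta/|Z|^2$. So the difficulty lies at real $z$. We begin with a consequence of the Thouless formula for trees \cite{BBGSS}, whose short derivation we include.

\begin{lm}\label{thouless}
The quantity $\EE\log^+|\Gamma_1/(Z+\Gamma_{K+1})|$ is bounded for $z$ in bounded subsets of $\HH$.
\end{lm}

\pf Let $a=-1/Z$ and $b=\Gamma_{K+1}$. These are independent copies of $\Gamma$, and $G=a/(1-ab)$. Define
$$
\Phi(z)=\EE\log|Z+b|-\frac{K+1}2\,\EE\log|1-ab|=-\frac12\EE\log|ab|-\frac{K-1}2\,\EE\log|1-ab|\ .
$$
With a dot for $\dd/\dd z$, symmetry gives
$2\partial_z\Phi=-\EE G-(K+1)\EE[G\dot b]+(K+1)\EE[G\dot b]=-\EE G$.
Also $\Phi(z)-\log|z|\to0$ as $z\to i\infty$. Therefore $\Phi(z)=\EE\langle\delta_0,\log|H-z|\,\delta_0\rangle$, which is bounded above on bounded sets.

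Let $t=\im b/\im(b-1/a)$ and $t'=\im a/\im(a-1/b)$. Then $|ab|^2=tt'/((1-t)(1-t'))$, so that
\begin{equation}\label{flux}
\EE\big[\log|ab|+(K-1)\log^+|ab|\big]\le\EE\big[\log t-K\log(1-t)\big]\ .
\end{equation}
Now $t$ is one of the $K+1$ exchangeable numbers $t_i=\im\Gamma_i/\im(Z+\Gamma_{K+1})$, whose sum is at most $1$. If $t_1$ is the largest, then $t_i\le\min(1-t_1,1/2)$ for $i\ge2$. Hence $\sum_i[\log t_i-K\log(1-t_i)]\le K^2\log2$, and the right side of \eqref{flux} is at most $K\log2$. Since $\log^+|1-ab|\le\log2+\log^+|ab|$, we obtain
$$
(K-1)\,\EE\log^+\frac1{|1-ab|}\le2\Phi(z)+(2K-1)\log2\ .
$$
Finally, $\Gamma_1/(Z+\Gamma_{K+1})$ has the law of $b/(Z+b)=1-1/(1-ab)$. \qed

\begin{lm}\label{tight}
The assertions of Theorem \ref{limit} other than the last one hold.
\end{lm}

\pf Let $z=E$ be real. Along a subsequence, the joint law of $(V,\Gamma_1,\dots,\Gamma_{K+1},Z)$ converges. In the limit $V$ and the $\Gamma_i$ are independent, $\Gamma_{K+1}$ is independent of all the other variables, and $-1/Z$ has the law of $\Gamma_1$. If $\Gamma_1,\dots,\Gamma_K$ are finite, $Z$ is given by \eqref{rec}. If exactly one of them is infinite, then $Z=\infty$. Put
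$$
p_\infty=\PP(\Gamma_1=\infty)=\PP(Z=0)\ ,\qquad p_0=\PP(\Gamma_1=0)=\PP(Z=\infty)\ .
$$
Then $Kp_\infty(1-p_\infty)^{K-1}\le p_0\le Kp_\infty$. Before the limit, $\PP(|Z|<\varepsilon)\le\sup_a\rho([a-\varepsilon,a+\varepsilon])$, so $p_\infty<1$.

Suppose that $p_\infty>0$, and hence $p_0>0$. By Lemma \ref{thouless}, the event $\{Z=0,\ \Gamma_{K+1}=0,\ \Gamma_i\ne0\}$ has probability zero for each $i\le K$. So, up to a null set, $Z=0$ if and only if $\Gamma_1=\dots=\Gamma_K=0$ and $V=E$. This says that $p_\infty=cp_0^K$ with $c=\rho(\{E\})<1$, and then $p_0\le Kp_\infty$ gives $Kp_0^{K-1}>1$. Let $f=1-p_0-p_\infty=\PP(Z\notin\{0,\infty\})$. We find
$$
f\ge(p_0+f)^K-p_\infty\ge(1-c)p_0^K+Kp_0^{K-1}f>f\ ,
$$
which is absurd. Thus $p_\infty=p_0=0$, and \eqref{rec} holds in the limit. For $z\in\HH$ this is obvious.

Suppose that $\Gamma$ has atoms, and let $A$ be the finite set of those of largest mass. The corresponding set for $Z$ is $A'=-1/A$. As $Z=\Gamma_1+W$, we must have $A'-W\subset A$, and so $A'-W=A$, almost surely. This is impossible because $W$ is not constant. Lastly, for real $z$, \eqref{rec} gives $\PP(\im\Gamma=0)=\PP(\im\Gamma=0)^K$. \qed

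\medskip
We write $X=\Gamma^\flat$ and $Y=Z^\flat$. As recalled in the appendix, projecting \eqref{rec} gives, in law,
\begin{equation}\label{realrec}
X=-\frac1Y\ ,\qquad Y=X_1+W^\flat\ ,\qquad W^\flat=z^\flat-V+X_2+\dots+X_K\ ,
\end{equation}
with independent copies $X_i$ of $X$.

\begin{lm}\label{holder}
For a limit law at a real point $E$, there is an $\alpha>0$ such that $\EE|X|^\alpha<\infty$.
\end{lm}

\pf Let $Q(r)=\sup_a\PP(|X-a|\le r)$, and let $q(r)$ be the same quantity for $Y$. Since there are no atoms, $Q(r)\to0$ as $r\to0$. A M\"obius map $g\in SL_2(\R)$ satisfies $|g(s)-g(t)|^2=g'(s)g'(t)|s-t|^2$. So the set on which $g'\ge c^2$ and $|g-a|\le r$ has diameter at most $2r/c^2$. Now $X$ is a M\"obius function of $Y$ with derivative $X^2$, whence
\begin{equation}\label{c1}
\PP(|X-a|\le r)\le q(r/\delta^2)\qquad\mbox{if }|a|\ge2\delta\mbox{ and }r\le\delta\ .
\end{equation}
With the other variables fixed, $X$ is also a M\"obius function of $-1/X_i$, which has the law of $Y$, and the derivative is $(XX_i)^2$. Since $|XY|=1$, one of $|X|,|XX_1|,\dots,|XX_K|$ is at least $c=1/(|E|+\|V\|_\infty+K)$. Therefore
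\begin{equation}\label{c2}
Q(r)\le(K+1)\,q(r/c^2)\ .
\end{equation}

Measure the distance between laws by testing against real $1$-Lipschitz functions $\chi$ with $|\chi|\le1/2$. Let $d(y)$ be the distance between $X$ and $y-X$, and let $\Omega=\{|X_1+X_2-y|\le r\}$. By symmetry,
$$
\PP(\Omega)=\EE\big[\one_\Omega(1+\chi(X_1)-\chi(X_2))\big]\le\EE\big[\one_\Omega(1+r+\chi(y-X_2)-\chi(X_2))\big]\ .
$$
For $r\le\delta\le c$ the last weight lies in $[0,3]$. Integrate first in $X_1$, using \eqref{c1} when $|y-X_2|\ge2\delta$ and \eqref{c2} otherwise, and then optimize in $\chi$. This gives
\begin{equation}\label{c3}
\PP(\Omega)\le\big(1+\delta-d(y)+3(K+1)Q(2\delta)\big)\,q(r/\delta^2)\ .
\end{equation}
By the triangle inequality, $d(y)+d(y')$ is at least the distance between $X$ and $X+y-y'$, which is positive for $y\ne y'$. Write $Y=X_1+X_2+S$, and resample the variable $V$ in $S$. It follows that $\EE\,d(a-S)\ge c_0>0$ for all $a$. Fix $\delta$ so small that $\delta+3(K+1)Q(2\delta)\le c_0/2$. Then \eqref{c3} yields $q(r)\le(1-c_0/2)q(r/\delta^2)$ for $r\le\delta$. Hence $q(r)\le Cr^{2\alpha}$ for some $\alpha>0$, and $\PP(|X|>t)\le q(1/t)$. \qed

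\medskip
Let
$$
g_W=\begin{pmatrix}0&-1\\1&W\end{pmatrix}\ ,\qquad g_W(a)=-\frac1{a+W}\ ,
$$
and let $g^{(n)}$ be a product of $n$ independent copies of $g_{W^\flat}$. By \eqref{realrec}, the law of $X$ is a stationary measure for $g_{W^\flat}$. We use the following results of Furstenberg, Guivarc'h and Raugi, and Li.

\begin{thm}\label{FL}{\rm\cite{F,GR}, \cite[Theorem 1.3]{Li}}
Let $g_1,g_2,\dots$ be independent and identically distributed in $SL_2(\R)$. Assume that $\EE\|g_1\|^\alpha<\infty$ for some $\alpha>0$, and that the support of $g_1$ generates a Zariski dense subgroup. Then for each vector $v\ne0$, $n^{-1}\log|g_n\cdots g_1v|$ converges almost surely to a positive constant. There is exactly one stationary probability measure $\mu$ on the projective line. It satisfies $\int\ee^{i\xi\vartheta}\chi\,\dd\mu\to0$ as $|\xi|\to\infty$ whenever $\chi$ is $C^1$, $\vartheta$ is $C^2$, and $\vartheta'\ne0$ on the support of $\chi$.
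\end{thm}

For a limit law at a real point, the moment condition holds by Lemma \ref{holder}. The group contains a nontrivial translation $g_s^{-1}g_t$ and its conjugate by $g_s$, which is unipotent and fixes $0$. So it is Zariski dense, and Theorem \ref{FL} applies.

\medskip
\noindent{\bf Proof of Theorem \ref{limit}:} Only the absolute continuity at real $z$ remains. By Theorem \ref{FL} and a cutoff near $\infty$, the Fourier transform of the law $\mu$ of $X$ tends to zero. Because $K\ge2$, {\em the same is true for $W^\flat$}.

Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\mathcal X=L^s(\R,\langle x\rangle^{2s-2}\dd x)\subset L^1(\R)$, where $1<s<2$ and $2-2/s\le\alpha$. The map $\iota u(x)=x^{-2}u(-1/x)$ is an isometry of $\mathcal X$, and translation by $t$ has norm at most $C\langle t\rangle^\alpha$. Hence convolution $\CC$ with the law of $W^\flat$ is bounded on $\mathcal X$.

We claim that $\one_{[-1,1]}\CC$ and $\CC\one_{[-1,1]}$ are compact. Up to a small error in norm, we may multiply the law of $W^\flat$ by a smooth compactly supported cutoff. Its Fourier transform still tends to zero, and the weight is now irrelevant. By Plancherel's theorem and interpolation with $L^1$, we may then mollify this measure, again with a small error in norm. The resulting operators are compact, which proves the claim. Consequently
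\begin{equation}\label{split}
\CC\iota\CC=\CC\one_{[-1,1]}\,\iota\,\CC+\CC\,\iota\,\one_{[-1,1]}\CC
\end{equation}
is compact, and so is the square of the Markov operator $P=\iota\CC$. The adjoint of $P$ fixes the functional $u\mapsto\int u$. By the Fredholm alternative, $Pu=u$ for some nonzero $u\in\mathcal X$. Then $|u|\le P|u|$, and the integrals are equal, so $P|u|=|u|$. By uniqueness of the stationary measure, $\mu$ is a multiple of $|u|\,\dd x$. \qed

\section{Propagation of regularity}

In \cite{CCC} the high frequencies are controlled by the Fisher information. We use instead a quantity that is insensitive to events of small probability. For a real random variable $X$, let
$$
\Delta_X(r,R)=\sup\big\{|\EE f'(X)|\ :\ f\in C^2(\R;\mathbb C)\ ,\ |f|\le R\ ,\ |f'|\le1\ ,\ |f''|\le1/r\big\}\ .
$$
It measures the oscillation of the law of $X$ between the scales $r$ and $R$. We call the functions $f$ in the supremum {\em admissible} for $(r,R)$.

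\begin{lm}\label{flat}
{\rm(a)} $\Delta_X(r,R)\le2\Delta_X(r,s)+\Delta_X(s,R)$ for all $s>0$.

\noindent{\rm(b)} If $\Delta_X(r,R)\le\delta\le1$ and $Y$ is given by \eqref{realrec}, then $\Delta_Y(r/\delta,\delta R)\le\delta^2$.
\end{lm}

\pf (a) Let $f$ be admissible for $(r,R)$, and let $f_s(x)$ be its average over $[x-s,x+s]$. Then $f_s$ is admissible for $(s,R)$, and $(f-f_s)/2$ is admissible for $(r,s)$.

(b) Let $f$ be admissible for $(r/\delta,\delta R)$, and put $f_1(x)=\EE f(x+X_1)$. All translates of $f$ are admissible for $(r,R)$, so $|f_1'|\le\delta$. Then all translates of $f_1/\delta$ are admissible for $(r,R)$. Hence $|\EE f'(X_1+X_2+t)|\le\delta^2$ for every $t$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{tiny}:} We may take $\delta\le1/20$. Suppose that $|\varphi_{z_j}(\xi_j)|>\delta$, with $z_j$ bounded and $\xi_j\to\infty$. Then $\im z_j\to0$, and along a subsequence $\Gamma(z_j)$ converges to a limit law at a real point.

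Iterating \eqref{realrec}, we have $X=g(Y)$ in law, where $g=g^{(n)}g_0$ is independent of $Y$ and $g_0(y)=-1/y$. This holds at each $z_j$ and in the limit. Note that
$$
(g^{(n)})'(x)=\frac{1+g^{(n)}(x)^2}{|g^{(n)}(x,1)^T|^2}\ .
$$
For the limit law and $x=-1/Y$, the law of the numerator does not depend on $n$, while the denominator tends to infinity in probability by Theorem \ref{FL}. So we can fix $n$ such that $\PP(0<g'(Y)<\delta)>1-\delta^2$. Choose a smooth function $0\le\chi(g,y)\le1$, compactly supported in $\{(g,y):0<g'(y)<\delta\}$, with $\EE\chi(g,Y)>1-\delta^2$. By weak convergence, this last inequality also holds at $z_j$ for large $j$. Put $\beta=\chi/g'$, and let $M\ge1$ bound $|\chi'|,|\beta|,|\beta'|$ and $|\beta''|$, the derivatives being taken in $y$.

{\em Large scales.} By Theorem \ref{limit}, the limit $X$ has a density. Approximating it in $L^1$ by a test function and integrating by parts, we find $R\le\delta$ such that $\Delta_X(r,R)\le\delta/4$ for all $r$. Let $s=\delta R/M$. Weak convergence is uniform on bounded equi-Lipschitz families. So at $z_j$, for large $j$,
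\begin{equation}\label{low}
\Delta_X(s,R)\le\delta/2\ .
\end{equation}

{\em Small scales.} Fix such a $j$, and suppose that $\Delta_X(r,R)\le\delta$ for some $r\le s$. Let $f$ be admissible for $(r/2,s)$, and for fixed $g$ put $\tilde f=(f\circ g)\beta$. Then $\tilde f'=(f'\circ g)\chi+(f\circ g)\beta'$, and
$$
|\tilde f|\le\delta R\ ,\qquad|\tilde f'|\le2\ ,\qquad|\tilde f''|\le\frac{2\delta}r+3M\le\frac{3\delta}r\ .
$$
So $\tilde f/3$ is admissible for $(r/\delta,\delta R)$. Conditioning on $g$ and using Lemma \ref{flat}(b),
$$
|\EE f'(X)|\le\EE[1-\chi(g,Y)]+Ms+3\Delta_Y(r/\delta,\delta R)\le5\delta^2\ .
$$
By Lemma \ref{flat}(a) and \eqref{low}, $\Delta_X(r/2,R)\le10\delta^2+\delta/2\le\delta$.

Starting from \eqref{low}, induction gives $\Delta_X(r,R)\le\delta$ for every $r>0$. The choice $f(x)=\ee^{i\xi x}/\xi$ now shows that $|\varphi_{z_j}(\xi)|\le\delta$ for all $\xi\ge1/R$. This is a contradiction. \qed

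\medskip
Next we pass to regularity of every order. Let $\Sch$ be the Schwartz space of $[0,\infty)$, let $e_a(\xi)=\ee^{i\xi a}$, and put
$$
\|h\|_n^2=\int_0^\infty\xi^n|h(\xi)|^2\dd\xi\ ,\qquad N_n(h)=\max_{0\le k\le n+1}\|h^{(k)}\|_n\ .
$$
We show in the appendix that the $N_n$ generate the topology of $\Sch$, and that there is a linear involution $J$ of $\Sch$ with $Je_a=e_{-1/a}$ and
\begin{equation}\label{iso}
\|(Jh)^{(k)}\|_n=\|h^{(n+1-k)}\|_n\ ,\qquad0\le k\le n+1\ .
\end{equation}
For $z\in\HH$ we have $\varphi=\varphi_z\in\Sch$, and \eqref{rec} becomes
\begin{equation}\label{four}
J\varphi=m\varphi^K\ ,\qquad m(\xi)=\EE\,\ee^{i\xi(z-V)}\ .
\end{equation}
Here $|m|\le1$ and $|\varphi|\le1$, and each derivative of $m$ is bounded uniformly for $|z|\le B$.

\begin{prop}\label{high}
For each $B$, the set $\{\varphi_z:z\in\HH,\ |z|\le B\}$ is bounded in $\Sch$.
\end{prop}

\pf We bound the finite numbers $N_n=N_n(\varphi)$ by induction. Write $\psi=m\varphi^K$. Integrating $(|h|^2)'$ from $\xi$ to $\infty$ gives
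\begin{equation}\label{sup}
\xi^n|h(\xi)|^2\le2\|h\|_n\|h'\|_n\ .
\end{equation}

For $n=0$, \eqref{iso} gives $\|\varphi'\|_0=\|\psi\|_0\le\|\varphi^2\|_0$. By Theorem \ref{tiny},
$$
\|\varphi\|_0=\|\psi'\|_0\le C\|\varphi^2\|_0+K\|\varphi'\|_0\le C\|\varphi^2\|_0\le C\delta\|\varphi\|_0+C_\delta\ .
$$
Taking $\delta$ small bounds $N_0$.

For $n=1$, Theorem \ref{tiny} and the bound on $N_0$ give $\|\varphi^2\|_1+\|\varphi\varphi'\|_1\le2\delta N_1+C_\delta$. Hence $\|\varphi''\|_1=\|\psi\|_1$ and $\|\varphi'\|_1=\|\psi'\|_1$ are at most $C\delta N_1+C_\delta$. By \eqref{sup}, so is $\|(\varphi')^2\|_1\le N_0(2\|\varphi'\|_1\|\varphi''\|_1)^{1/2}$. By the Leibniz rule, so is $\|\varphi\|_1=\|\psi''\|_1$. Taking $\delta$ small bounds $N_1$.

Let $n\ge2$ and $l\le n+1$. Then $\psi^{(l)}$ is a sum of terms $m^{(l_0)}\varphi^{(l_1)}\cdots\varphi^{(l_K)}$ with $l_1\ge\dots\ge l_K$, and necessarily $l_2\le n-1$. If $l_1\le n$, choose integers $0\le j_i\le n-1$ with sum $n$, such that $j_1\ge l_1-1$ and $j_i\ge l_i$ for $i\ge2$. This is possible since $\sum_{i\ge1}l_i\le n+1$ and $K(n-1)\ge n$. The norm $\|\cdot\|_n$ of the term is at most
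$$
C\,\|\varphi^{(l_1)}\|_{j_1}\prod_{i\ge2}\sup_\xi\xi^{j_i/2}|\varphi^{(l_i)}(\xi)|\ ,
$$
which is bounded by \eqref{sup} and the induction hypothesis. This bounds $\|\psi^{(l)}\|_n$ for $l\le n$, and in particular $\|\varphi^{(n+1)}\|_n=\|\psi\|_n$. That in turn bounds the only remaining term, $Km\varphi^{K-1}\varphi^{(n+1)}$. Since $N_n(\varphi)=N_n(\psi)$, the induction is complete. \qed

\medskip
Bounded subsets of $\Sch$ are relatively compact. So $\varphi_{z_j}$ converges in $\Sch$ along any sequence that defines a limit law, and in the limit $X$, $Y$ and $W^\flat$ have continuous densities. It remains to show that the limit of $\varphi_{z_j}$ does not depend on the sequence. For this we need two substitutes for $\im\Gamma$ when the limit law is real. Both will be used again in Section 4.

\begin{lm}\label{ell}
Suppose that a limit law is real and that its support is not $\R$. Then there is a function $\ell$ such that, almost surely in \eqref{realrec}, $0<\ell(X)\le C\langle X\rangle^2$ and
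$$
\ell(X)\ge X^2\sum_{i=1}^K\ell(X_i)\ .
$$
The last inequality is strict with positive probability.
\end{lm}

\pf Let $S$ and $S'=-1/S$ be the supports of $X$ and $Y$ in the circle $\R\cup\{\infty\}$. As the density is continuous, $X$ lies almost surely in the interior $O$ of $S$. If $\infty\in O$, then $X_1+X_2$, and with it $Y$ and $X$, would have full support. So the components of $O$ are intervals of $\R$, and at most one is unbounded. At least one is bounded. Otherwise $S$ and $S'$ would be half lines with the same direction, and the orientation preserving map $-1/x$ would fix their endpoint $\infty$.

For $x\in O$, define $\ell_S(x)$ by $1/\ell_S(x)={\rm diam}\{1/(x-y):y\notin S\}$. Considering two fixed points $y$ gives $\ell_S(x)\le C\langle x\rangle^2$. For $x=-1/y$ and $x'=-1/y'$ we have $1/(x-x')=y^2/(y-y')-y$, so $\ell_S(X)=X^2\ell_{S'}(Y)$. Let $(X_i-s_i,X_i+t_i)$ be the component of $O$ containing $X_i$. Then $\ell_S(X_i)=(1/s_i+1/t_i)^{-1}$. Moreover $S'$ contains $(Y-\sum s_i,Y+\sum t_i)$, and so
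$$
\ell_{S'}(Y)\ge\Big(\frac1{\sum s_i}+\frac1{\sum t_i}\Big)^{-1}\ge\sum_i\Big(\frac1{s_i}+\frac1{t_i}\Big)^{-1}
$$
by concavity of the harmonic mean. The last inequality is strict if all the $X_i$ lie in one bounded component and $X_1\ne X_2$. Take $\ell=\ell_S$. \qed

\medskip
For $a\in\HH^*$ let $g^\#(a)=|(a,1)|^2/|g(a,1)^T|^2$ be the spherical derivative of $g$. It obeys the chain rule, and $g^\#\ge\|g\|^{-2}$. In particular $g_W^\#(a)=\langle a\rangle^2/\langle a+W\rangle^2$ and $g_W^\#(\infty)=1$.

\begin{lm}\label{sigma}
For every limit law there is a probability measure $\sigma$ on $\HH^*$ such that, for all Borel $\chi\ge0$,
\begin{equation}\label{sig}
\int\chi\,\dd\sigma\ge K\int\EE\big[g_W^\#(a)\,\chi(g_W(a))\big]\,\dd\sigma(a)\ .
\end{equation}
\end{lm}

\pf Let $\sigma_j$ be the law of $\Gamma(z_j)$, weighted by $\im a/\langle a\rangle^2$ and normalized. Since
$$
\frac{\im\Gamma}{\langle\Gamma\rangle^2}=\frac{\im Z}{\langle Z\rangle^2}\ge\sum_{i=1}^K\frac{\im\Gamma_i}{\langle Z\rangle^2}\ ,
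$$
\eqref{sig} holds at $z_j$ by symmetry. Let $\sigma$ be a weak limit point of the $\sigma_j$. For continuous $\chi\ge0$ the integrand is nonnegative and continuous in $(a,W)\in\HH^*\times\Hb$, so the inequality passes to the limit. Being an inequality between measures, it extends to Borel $\chi$. \qed

\begin{lm}\label{inj}
For a limit law, let $\omega=\EE e_W$. If $h\in\Sch$, $h(0)=0$ and $Jh=K\omega h$, then $h=0$.
\end{lm}

\pf Suppose that $h\ne0$. Let $\LL h(a)=\int_0^\infty\ee^{i\xi a}h(\xi)\dd\xi$, and put $F=\LL Jh$ and $\tilde F=\LL h$. These functions are nonzero, holomorphic in $\HH$, continuous on $\Hb$, and $O(\langle a\rangle^{-2})$. By the hypothesis and \eqref{lap},
\begin{equation}\label{eig}
F(a)=K\,\EE\tilde F(a+W)\ ,\qquad\tilde F(a)=a^{-2}F(-1/a)\ .
\end{equation}
The zeros of $F$ form a countable set in $\HH$ and a Lebesgue null set in $\R$. So $F(\Gamma)\ne0$ almost surely, by Theorem \ref{limit}. In the notation of \eqref{rec}, \eqref{eig} gives $F(\Gamma_1)=K\EE[\Gamma^2F(\Gamma)\,|\,\Gamma_1]$. Suppose that a function $\ell$ satisfies $0<\ell(\Gamma)\le C\langle\Gamma\rangle^2$ and $\ell(\Gamma)\ge|\Gamma|^2\sum_i\ell(\Gamma_i)$. Then
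\begin{equation}\label{chain}
\EE\big[\ell(\Gamma_1)|F(\Gamma_1)|\big]\le\EE\Big[\sum_{i=1}^K\ell(\Gamma_i)|\Gamma|^2|F(\Gamma)|\Big]\le\EE\big[\ell(\Gamma)|F(\Gamma)|\big]\ .
\end{equation}
The two ends are equal and finite, so both inequalities are equalities.

{\em Case 1: $\im\Gamma>0$.} Take $\ell=\im$. Equality in the first inequality forces $\Gamma^2F(\Gamma)$ to be a positive multiple of both $F(\Gamma_1)$ and $F(\Gamma_2)$. By independence, $\arg F(\Gamma_1)$ is then constant. So $\Gamma^2>0$, contrary to $\im\Gamma>0$.

{\em Case 2: $\Gamma$ is real and its support is not $\R$.} With $\ell$ from Lemma \ref{ell}, the second inequality in \eqref{chain} is strict, which is a contradiction.

{\em Case 3: $\Gamma$ is real with support $\R$.} The function $b(a)=\langle a\rangle^2|F(a)|$ is continuous on $\HH^*$. For finite $a$, \eqref{eig} gives
\begin{equation}\label{sub}
b(a)\le K\langle a\rangle^2\,\EE|\tilde F(a+W)|=K\,\EE\big[g_W^\#(a)\,b(g_W(a))\big]\ .
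\end{equation}
At $a=\infty$ the two ends are equal, since $b(\infty)=|(Jh)'(0)|=K|h'(0)|=Kb(0)$. By \eqref{sig} with $\chi=b$, equality holds in \eqref{sub} for $\sigma$-almost every $a$. Also \eqref{sig} excludes $\sigma=\delta_\infty$, as $g_W(\infty)=0$. So there is a finite $a$ with $|\EE\tilde F(a+W)|=\EE|\tilde F(a+W)|$. Since $W$ has support $\R$, $\tilde F$ maps the line $a+\R$ into a closed ray from the origin. But $\int_\R\tilde F(a+t)\dd t=0$ by Cauchy's theorem. Thus $\tilde F$ vanishes on that line, and hence everywhere, a contradiction. \qed

\begin{thm}\label{strong}
The map $z\mapsto\varphi_z$ extends to a continuous map from $\Hb$ to $\Sch$.
\end{thm}

\pf The map is holomorphic from $\HH$ to $\Sch$. It suffices to show that $h=\partial_z\varphi_z$ stays bounded in $\Sch$ for $|z|\le B$. Differentiating \eqref{four} gives
$$
Jh=K\omega h+f\ ,\qquad h(0)=0\ ,
$$
where $\omega=m\varphi^{K-1}$ and $f=i\xi m\varphi^K$ are bounded in $\Sch$ by Proposition \ref{high}. Let $n\ge1$. By the Leibniz rule,
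$$
\|(\omega h)^{(l)}\|_n\le CN_{n-1}(h)\quad(l\le n)\ ,\qquad\|(\omega h)^{(n+1)}\|_n\le\|h^{(n+1)}\|_n+CN_{n-1}(h)\ .
$$
With \eqref{iso}, the first bound controls $\|h^{(k)}\|_n$ for $1\le k\le n+1$, and then the second controls $\|h\|_n$. Thus $N_n(h)\le C_n(N_{n-1}(h)+1)$.

Suppose that $N_0(h)\to\infty$ along a bounded sequence $z_j$. Then $h/N_0(h)$ is bounded in $\Sch$. Along a subsequence it converges to a nonzero function, and $\Gamma(z_j)$ converges to a limit law. The limiting function contradicts Lemma \ref{inj}. \qed

\section{Extended and localized states}

For $z\in\Hb$, let $u_z$, $k_z$ and $w_z$ be the densities of $X$, $Y$ and $W^\flat$. By Theorem \ref{strong} they are well defined, and continuous in $z$ in $L^2\cap L^\infty$. Integrating by parts twice in $u_z(x)=\pi^{-1}\re\int_0^\infty\ee^{-i\xi x}\varphi_z(\xi)\dd\xi$, and likewise for the other two, shows that they are at most $C\langle x\rangle^{-2}$.

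Let $\tau$ be the spectral measure of $H$ for $\delta_0$, and let $P_a$ be the Poisson kernel. Since $\im G=\pi(P_Z*P_{\Gamma_{K+1}})(0)$, Tonelli's theorem gives
\begin{equation}\label{dos}
\EE\im G(z)=\pi\nu(z)\ ,\qquad\nu(z)=\int_\R k_z(-x)u_z(x)\,\dd x\ .
\end{equation}
Hence $\EE\tau=\nu(E)\dd E$. By homogeneity of $\mathbb B$, it suffices to prove the statements on spectral type for $\tau$. We may ignore the set $\{\nu=0\}$ and any deterministic Lebesgue null set. For almost every $E$, $\Gamma(E+i0)$ exists almost surely, and its law is a limit law at $E$.

Write $T_E=U\CC$, where $\CC f=w_E*f$, and $Uf(x)=|x|^{-1}f(-1/x)$ is unitary on $L^2(\R)$. Operators of this form go back to Kunz and Souillard \cite{KS80}.

\begin{lm}\label{Tlem}
The function $\kappa$ is continuous and positive, and $T_E^*h=\kappa(E)h$ for some nonzero $h\ge0$ in $L^2(\R)$. For $n\ge1$ and $0<\varepsilon<1/3$,
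\begin{equation}\label{twoside}
\EE\|g^{(n)}\|^{-1}\le\kappa(E)^n\ ,\qquad\|T_E^{n+4}\|\le C_{E,\varepsilon}\,\EE\|g^{(n)}\|^{-1+2\varepsilon}\ .
\end{equation}
\end{lm}

\pf We have $T^*f(x)=\EE[f(g(x))\sqrt{g'(x)}]$ with $g=g_{W^\flat}$. For $e(x)=\langle x\rangle^{-1}$ it follows that
$$
\langle T^ne,e\rangle=\EE\int_0^\pi\frac{\dd\vartheta}{|g^{(n)}(\cos\vartheta,\sin\vartheta)^T|}\ .
$$
So $\|T^n\|\ge\EE\|g^{(n)}\|^{-1}$. The right side is supermultiplicative in $n$, which gives the first bound. For $g\in SL_2(\R)$ and a suitable $\vartheta_0$,
$$
|g(\cos\vartheta,\sin\vartheta)^T|\ge\max\big(\|g\||\cos(\vartheta-\vartheta_0)|,\|g\|^{-1}\big)\ge\|g\|^{1-2\varepsilon}|\cos(\vartheta-\vartheta_0)|^{1-\varepsilon}\ .
$$
Thus $\langle T^ne,e\rangle\le C_\varepsilon\EE\|g^{(n)}\|^{-1+2\varepsilon}$. If $\|f\|_{L^2}\le1$, then $w*f$ is bounded, so $|Tf|\le C/|x|$, while $\|Tf\|_{L^2}\le1$. As $w\le C\langle x\rangle^{-2}$, we get $|w*Tf|\le Ce$. As $Ue=e$, we get $|T^2f|\le Ce$. In the same way $|T^{*2}f|\le Ce$. Hence $\|T^{n+4}\|\le C\langle T^ne,e\rangle$, which gives the second bound.

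The operators $\one_{[-1,1]}\CC$ and $\CC\one_{[-1,1]}$ are Hilbert--Schmidt. By \eqref{split} with $U$ in place of $\iota$, $T_E^2$ is compact. It is norm continuous in $E$ by Theorem \ref{strong}, so $\kappa$ is continuous. The Krein--Rutman theorem gives a nonzero $h_0\ge0$ with $T^{*2}h_0=\kappa^2h_0$, and we take $h=\kappa h_0+T^*h_0$. \qed

\medskip
Part (b) of the next lemma plays the role of the resonant delocalization theorem of \cite{AW}.

\begin{lm}\label{dich}
Consider a limit law at a real point $E$.

\noindent{\rm(a)} If $\im\Gamma>0$ almost surely, then $K\kappa(E)>1$.

\noindent{\rm(b)} If $\Gamma$ is real and $\nu(E)>0$, then $u_E(x)>0$ for $x\ne0$, and $K\kappa(E)\le1$.
\end{lm}

\pf (a) For $a\in\HH$ let $s_a(x)=\sqrt{\im a}/|x-a|$. Then $\|s_a\|_{L^2}^2=\pi$ and $Us_a=s_{-1/a}$. The function $b\mapsto1/(x-a-b)$ is bounded and holomorphic on $\HH$, so $\EE|x-a-W^\flat|^{-1}\ge\EE|x-a-W|^{-1}$. Put $f=\EE s_\Gamma$. For almost every $x$,
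$$
K(w_E*f)(x)\ge\EE\,\frac{\sum_{i=1}^K\sqrt{\im\Gamma_i}}{|x-Z|}>\EE s_Z(x)\ ,
$$
because $\im Z=\sum_i\im\Gamma_i$. Applying $U$ gives $KT_Ef>f$ almost everywhere. Now take the scalar product with the eigenfunction $h$ of Lemma \ref{Tlem}.

(b) Let $F(x)=k_E(-x)$. Since $u_E(x)=x^{-2}k_E(-1/x)$ and $k_E=w_E*u_E$,
$$
\EE[X^2F(X)\,|\,X_1]=\EE[u_E(-X_1-W)\,|\,X_1]=F(X_1)\ .
$$
If the support of $X$ were not $\R$, Lemma \ref{ell} would give $\EE[\ell(X)F(X)]\ge K\EE[\ell(X)F(X)]$. Then $F(X)=0$ almost surely, and $\nu(E)=0$. So $\{u_E>0\}$ is open and dense. It follows in turn that $u_E*u_E$ and $k_E$ are positive everywhere, that $u_E>0$ away from $0$, and, as $V$ is not constant, that $w_E>0$ everywhere.

We claim that for all points $x,y$ of the projective line and $0<\varepsilon\le1$, the following has probability at least $c\varepsilon$: the matrix $g^{(3)}=g_{W_1}g_{W_2}g_{W_3}$ has all $|W_i|\le3$, and it maps $x$ to within an angle $C\varepsilon$ of $y$. Indeed, with probability at least $c$ we have $|W_1|,|W_3|\le3$, $|g_{W_3}(x)|\le1$ and $|g_{W_1}^{-1}(y)|\ge1$. Then $g^{(3)}(x)=y$ for one value of $W_2$ in $[-2,2]$, and it suffices that $W_2$ be within $\varepsilon$ of that value.

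Write $g^{(2n+3)}=\hat g\,g^{(3)}\check g$, with $\hat g$ and $\check g$ independent copies of $g^{(n)}$. Let $p_j=\PP(\ee^j\le\|g^{(n)}\|<\ee^{j+1})$ for $j\ge0$. Suppose that the norms of $\hat g$ and $\check g$ both lie in this range. Apply the claim with $\varepsilon=\ee^{-2j}$, with $x$ the image of the most expanded direction of $\check g$, and with $y$ the most contracted direction of $\hat g$. On the event of the claim, the singular value decomposition shows that $\|g^{(2n+3)}\|\le C$. On the other hand, iterating \eqref{sig} from $\chi=1$ gives $\EE\|g^{(l)}\|^{-2}\le K^{-l}$ for all $l$. Therefore
$$
c\,p_j^2\,\ee^{-2j}\le\EE\|g^{(2n+3)}\|^{-2}\le K^{-2n}\ .
$$
Consequently, for $0<\varepsilon<1/3$,
$$
\EE\|g^{(n)}\|^{-1+2\varepsilon}\le\sum_j(p_j\ee^{-j})^{1-3\varepsilon}\ee^{-\varepsilon j}\le C_\varepsilon K^{-n(1-3\varepsilon)}\ .
$$
By \eqref{twoside}, $\kappa(E)\le1/K$. \qed

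\medskip
We next show that the Green function is square summable, also in the critical case. The argument uses strict concavity, in the spirit of the theory of the smoothing transformation \cite{DL}.

\begin{lm}\label{l2}
For almost every $E$ with $\nu(E)>0$ and $K\kappa(E)\le1$, the variable $D_E=\sup_{\eta>0}\eta^{-1}\im\Gamma(E+i\eta)$ is almost surely finite.
\end{lm}

\pf For each vertex $y$ of the rooted tree, let $X_y$ be the boundary value at $E$ of the Green function of the subtree rooted at $y$. These values are real by Lemma \ref{dich}(a). Let $\psi(x)$ be the product of the $X_y$ along the path from the root to $x$, endpoints included. By \eqref{rec}, $(H^+-E)\psi=\delta_0$. If $\psi\in\ell^2$, then
$$
\eta^{-1}\im\Gamma(E+i\eta)=\|(H^+-E-i\eta)^{-1}(H^+-E)\psi\|^2\le\|\psi\|^2\ .
$$
So it suffices to show that $\psi\in\ell^2$ almost surely.

Let $S_n^2=\sum_{|x|<n}\psi(x)^2$, and let $S_{n,i}$ be the same quantity for the $i$th subtree of the root. Then $S_{n+1}^2=X^2(1+\sum_iS_{n,i}^2)$. Hence $\PP(\psi\in\ell^2)$ equals its own $K$th power, and is $0$ or $1$. Also
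$$
S_{n+1}\le|X|\Big(1+\sum_{i=1}^KS_{n,i}-\frac12\min(S_{n,1},S_{n,2})\Big)\ .
$$
Take $h$ from Lemma \ref{Tlem}. The conditional expectation of $h(X)|X|$ given the $i$th subtree is $(T_E^*h)(X_i)=\kappa h(X_i)$. The number $c=\EE[h(X)|X|]$ is finite, and it is positive by Lemma \ref{dich}(b). So $a_n=\EE[h(X)S_n]$ satisfies $a_0=0$ and
$$
0\le a_{n+1}\le c+K\kappa\,a_n-\frac12\EE\big[h(X)|X|\min(S_{n,1},S_{n,2})\big]\ .
$$
If $\psi\notin\ell^2$ almost surely, the last expectation increases to infinity. As $K\kappa\le1$, this makes $a_n$ negative for large $n$, which is absurd. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} The continuity of $\kappa$ is in Lemma \ref{Tlem}.

{\em Absolutely continuous spectrum.} Let $A=\{K\kappa>1,\ \nu>0\}$. By Lemma \ref{dich}(b), for almost every $E\in A$ we have $\im\Gamma(E+i0)>0$ almost surely. The computation \eqref{dos} then applies to the boundary values themselves, and gives $\EE\im G(E+i0)=\pi\nu(E)$. Therefore $\EE\tau_{\rm ac}(A)=\int_A\nu\,\dd E=\EE\tau(A)$. So the singular part of $\tau$ almost surely vanishes on $A$.

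{\em Pure point spectrum.} The Simon--Wolff criterion \cite{SW} is not available for singular $\rho$, and we replace it using the bound on $k_z$. Let $A'=\{K\kappa\le1,\ \nu>0\}$, which is bounded. Fix $M>0$. For $z=E+i\eta$ with $E\in A'$ and $\eta\le1$, let $\Omega$ be the event that $\im\Gamma_i(z)\le M\eta$ for all $i\le K+1$. The conditional expectation of $\im G$ given $\Gamma_i$ is $\pi(k_z*P_{\Gamma_i})(0)\le C$. Hence
\begin{equation}\label{bad}
\EE[\one_{\Omega^c}\im G(z)]\le C\,\PP(D_E>M)\ .
\end{equation}
On $\Omega$ we have $\im G=|G|^2\im(-1/G)\le M'\eta|G|^2$, with $M'=1+(K+1)M$. Split $\tau=\tau_c+\tau_p$ into its continuous and point parts, and $G=G_c+G_p$ accordingly. By the Schwarz inequality $\eta|G_p|^2\le\im G_p$, and so
\begin{equation}\label{sw}
\im G_c\le\one_{\Omega^c}\im G+2M'\eta|G_c|^2+\min(\im G_c,2M'\im G_p)\ .
\end{equation}
The integrals in $E$ of the last two terms are bounded by $2\pi M'$ and $\pi$, and both tend to zero with $\eta$. For the first, this is because $\tau_c$ has no atoms and
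$$
\eta\int_\R|G_c(E+i\eta)|^2\dd E=\iint\frac{4\pi\eta^2}{(s-t)^2+4\eta^2}\,\dd\tau_c(s)\,\dd\tau_c(t)\ .
$$
For the second, it is because $\tau_c$ and $\tau_p$ are carried by disjoint compact sets, up to arbitrarily small mass. Next, $\EE\tau_c\le\nu\,\dd E$ is absolutely continuous, so its Poisson integral converges to it in $L^1$. Integrate \eqref{sw} over $A'$, take expectations, and let $\eta\to0$. By \eqref{bad},
$$
\pi\,\EE\tau_c(A')\le C\int_{A'}\PP(D_E>M)\,\dd E\ .
$$
By Lemma \ref{l2}, the right side tends to zero as $M\to\infty$.

{\em Dynamical localization.} We adapt the method of \cite{KS80}. Choose a bounded open set $I'\supset I$ whose closure lies in $\{K\kappa<1\}$. By norm continuity and compactness, $\|T_E^n\|\le C\theta^n$ on $I'$ for some $\theta<1/K$. Fix $x$ with $|x|=n\ge1$. The supremum in \eqref{dynloc} is at most $|\tau_x|(I')$, where $\tau_x$ is the spectral measure of $H$ for the pair $\delta_x,\delta_0$.

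Let $\hat H$ be the operator on the ball of radius $L>n$ with potential $V_y+\eta\zeta_y$, where the $\zeta_y$ are independent standard Cauchy variables. Its Green function $\hat G(0,x;E)$ is a rational function of $E$, whose residues are, up to sign, the atoms of $\hat\tau_x$. Thus
\begin{equation}\label{weak1}
|\hat\tau_x|(I')\le\liminf_{t\to\infty}\ \frac t2\,\big|\{E\in I':|\hat G(0,x;E)|>t\}\big|\ .
\end{equation}
For fixed real $E$, the resolvent identity gives $|\hat G(0,x;E)|=|\hat X_1\cdots\hat X_n|/|\hat Y+\hat X_1|$. Here $\hat X_j$ is the Green function of the subtree rooted at the $j$th vertex of the path from $0$ to $x$. We have $\hat X_j=-1/(\hat X_{j+1}+\hat W_j)$, and the variables $\hat Y,\hat W_1,\dots,\hat W_{n-1},-1/\hat X_n$ are independent. Call their densities $\hat k,\hat w_1,\dots,\hat w_{n-1},\tilde k$, and let $\hat T_jf=U(\hat w_j*f)$.

By a change of variables, the law of $\hat X_1$ weighted by $|\hat X_1\cdots\hat X_n|$ has density $\hat T_1\cdots\hat T_{n-1}U\tilde k$. Also $\PP(|\hat Y+y|<s)\le2s\,\mathcal M\hat k(-y)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator, which is bounded on $L^2$. So \eqref{weak1} and Fatou's lemma give
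\begin{equation}\label{ks}
\EE|\hat\tau_x|(I')\le C\int_{I'}\|\hat k\|_{L^2}\|\tilde k\|_{L^2}\|\hat T_1\cdots\hat T_{n-1}\|\,\dd E\ .
\end{equation}

By induction from the leaves, these densities are the Cauchy projections of the corresponding variables for the potential $V$ on the ball, at the complex energy $z=E+i\eta$. Their Fourier transforms are bounded by $\ee^{-\eta|\xi|}$. As $L\to\infty$ they converge uniformly to those of $k_z$ or $w_z$, by strong resolvent convergence. Letting first $L\to\infty$, and then $\eta\to0$ with the help of Theorem \ref{strong}, the right side of \eqref{ks} tends to
$$
C\int_{I'}\|k_E\|_{L^2}^2\|T_E^{n-1}\|\,\dd E\le C\theta^n\ .
$$
Take a sequence with $\eta\to0$, and with $L\to\infty$ fast enough to realize this limit. Then $\hat H\to H$ on finitely supported vectors, so $\hat\tau_x\to\tau_x$ weakly. Total variation on an open set is lower semicontinuous, and Fatou's lemma gives \eqref{dynloc}. \qed

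\section{Small disorder, large disorder and the spectral edge}

We now estimate $\kappa$ in the three regimes of Theorem \ref{regimes}. For small disorder we use the convexity argument of Froese, Hasler and Spitzer \cite{FHS}, as extended to the band edges by Drogin and Smart \cite{DrS}. A qualitative form of it is enough.

\medskip
\noindent{\bf Proof of Theorem \ref{regimes}:} (a) We show that $K\kappa>1$ on the spectrum if $v_+-v_-$ is small. If not, after a shift of the energy there are laws $\rho_j$ supported in $[0,1/j]$, and energies $E_j\to E\in[-2\sqrt K,2\sqrt K]$, with $K\kappa_j(E_j)\le1$. By Lemma \ref{dich}(a), every limit law for $\rho_j$ at $E_j$ is real, and so it equals $\mu_{E_j}$. Choose $z_j=E_j+i\eta_j$ with $\eta_j\to0$, such that the law of $\Gamma=\Gamma(z_j)$ for $\rho_j$ is within Prokhorov distance $1/j$ of $\mu_{E_j}$.

The map $\Psi(a)=-1/(E+Ka)$ is elliptic or parabolic. So there are points $a_j$ in a bounded subset of $\HH$ such that all the maps $a\mapsto-1/(z_j-v+Ka)$, $0\le v\le1/j$, move $a_j$ by a hyperbolic distance at most $s_j$, where $s_j\to0$. Put
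$$
q(a)=|a-\re a_j|^2+(\im a_j)^2\ ,\qquad c(a)=C_j\,\frac{q(a)}{\im a}\ ,
$$
with $C_j$ chosen so that $\EE c(\Gamma)^2=1$. The function $c$ is convex, and it is a multiple of $\cosh{\rm dist}(a,a_j)$. Let $A$ be the average of $\Gamma_1,\dots,\Gamma_K$. By the Schwarz--Pick lemma, $c(\Gamma)\le\ee^{s_j}c(A)$. Therefore
$$
\ee^{-2s_j}\le\EE c(A)^2\le\EE\Big(\frac1K\sum_ic(\Gamma_i)\Big)^2=1-\Big(1-\frac1K\Big){\rm Var}\,c(\Gamma)\ .
$$
It follows that $c(\Gamma_i)$ and $c(A)$ tend to $1$ in probability. Hence so does
$$
\frac{\sum_ic(\Gamma_i)\im\Gamma_i}{c(A)\sum_i\im\Gamma_i}=\frac{\sum_iq(\Gamma_i)}{Kq(A)}=1+\frac{\sum_i|\Gamma_i-A|^2}{Kq(A)}\ .
$$
Thus $|\Gamma_i-A|/\langle A\rangle\to0$ in probability. As $\Gamma_1$ and $\Gamma_2$ are independent, along a subsequence the $\Gamma_i$ and $A$ converge in probability to one constant $\gamma\in\HH^*$, and $\gamma=\Psi(\gamma)$. So $\gamma$ is finite, and it is real by the choice of $z_j$. This forces $E=\pm2\sqrt K$ and $\gamma=\mp1/\sqrt K$.

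Therefore the law with density $w_{E_j}$ converges weakly to the point mass at $t=\pm(\sqrt K+1/\sqrt K)$. By \eqref{twoside}, $\liminf_j\kappa_j(E_j)\ge\|g_t^n\|^{-1/n}$ for every $n$. The matrix $g_t$ has spectral radius $\sqrt K$. So $\liminf_jK\kappa_j(E_j)\ge\sqrt K>1$, a contradiction.

(b) Let $q=\sup_a\rho([a-1,a+1])$. Every interval of length $2$ has mass at most $q$ under $w_E$. By the Schwarz inequality, $\one_{[-1,1]}\CC$ and $\CC\one_{[-1,1]}$ have norm at most $\sqrt q$ on $L^2$. By \eqref{split} with $U$ in place of $\iota$, $\kappa(E)^2\le\|T_E^2\|\le2\sqrt q<K^{-2}$ for every $E$.

(c) For real $E<E_-$, comparison with the constant potential $v_-$ gives $0\le\Gamma(E)\le K^{-1/2}$. By Theorem \ref{strong}, $\mu_{E_-}$ is carried by $[0,K^{-1/2}]$. For $x$ in this interval and $E=E_-$,
$$
V-v_-+\sqrt K\le-(x+W^\flat)\le V-v_-+2\sqrt K\ .
$$
So $g=g_{W^\flat}$ maps the interval into itself, and $g(x,1)^T=(x+W^\flat)(g(x),1)^T$. Applying $g^{(n)}$ to the basis $(0,1)^T$, $(K^{-1/2},1)^T$, we find
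$$
\prod_{j=1}^n(V_j-v_-+\sqrt K)\le\|g^{(n)}\|\le C\prod_{j=1}^n(V_j-v_-+2\sqrt K)\ ,
$$
with independent $V_j$ of law $\rho$. Insert this in \eqref{twoside}, take $n$th roots, and let $n\to\infty$ and then $\varepsilon\to0$. This gives \eqref{edge}. \qed

\section*{Appendix: The inversion of the half plane}
\setcounter{equation}{0}\setcounter{subsection}{0}
\def\theequation{{A.\arabic{equation}}}
\def\thesubsection{{A.\arabic{subsection}}}

The facts below are essentially known. The Cauchy projection is used for the same recursion in \cite{DrS}. The operator $J$, and norms of the type $N_n$, come from the supersymmetric formalism of \cite{CK,KSp,Kl}. We give direct derivations.

\subsection{The Cauchy projection}

For $a\in\HH$, the variable $a^\flat$ has the density $P_a(x)=\im a/(\pi|x-a|^2)$. So $\EE f(a^\flat)=f(a)$ for every $f$ that is bounded and continuous on $\Hb$ and holomorphic in $\HH$. In particular $\EE\,\ee^{i\xi a^\flat}=\ee^{i\xi a}$ for $\xi\ge0$. Hence $P_a*P_b=P_{a+b}$, and the projection commutes with sums of independent variables. A computation gives $x^{-2}P_a(-1/x)=P_{-1/a}(x)$, so it also commutes with the inversion. This proves \eqref{realrec}. It is clear from the definition that the projection preserves weak convergence on $\Hb$.

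\subsection{The inversion in Fourier variables}

By Hardy's inequality, $\|h\|_n\le2\|h'\|_{n+2}$ for $h\in\Sch$. Thus $\|h^{(k)}\|_n\le2^k\|h^{(2k)}\|_{n+2k}\le2^kN_{n+2k}(h)$, and the $N_n$ generate the topology of $\Sch$. The span of the $e_a$, $a\in\HH$, is dense in $\Sch$, because a tempered distribution supported in $[0,\infty)$ is determined by its Laplace transform. On this span define $Je_a=e_{-1/a}$. We have
$$
\int_0^\infty\xi^n\,e_a^{(k)}\,\overline{e_b^{(k)}}\,\dd\xi=\frac{n!\,(a\bar b)^k}{(-i(a-\bar b))^{n+1}}\ .
$$
Replacing $a,b$ by $-1/a,-1/b$ on the right has the same effect as replacing $k$ by $n+1-k$. This proves \eqref{iso} on the span. So $J$ extends to a continuous involution of $\Sch$ satisfying \eqref{iso}.

The identities
\begin{equation}\label{lap}
(Jh)(0)=h(0)\ ,\qquad\LL h(a)=\frac{i\,h(0)}a+\frac1{a^2}\,(\LL Jh)\Big(-\frac1a\Big)
\end{equation}
are checked at once for $h=e_b$, since $\LL e_b(a)=i/(a+b)$. By density they hold for all $h\in\Sch$ and $a\in\Hb\setminus\{0\}$. Finally, if $h(0)=0$, integration by parts shows that $a^2\LL h(a)\to-h'(0)$ as $a\to\infty$ in $\Hb$.

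\end{document}
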